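\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\AA}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\gm}{\mathfrak{g}}
\newcommand{\cc}[1]{\overline{#1}}
\newcommand{\dbar}{\overline{\partial}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}

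\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rema}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{lmma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thrm}[defn]{Theorem}
\newtheorem{corl}[defn]{Corollary}

\title[Tilings of closed polyhedral surfaces]{Domino and lozenge tilings of closed polyhedral surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study uniformly random domino and lozenge tilings of closed oriented surfaces that are glued from small squares or equilateral triangles and approximate a flat surface with finitely many cone points. The genus and the numbers of tiles at the cone points are arbitrary, and the dimer graph need not be bipartite: the surface of a cube and fullerenes are among the examples. We prove that the height function converges to a twisted compactified free field, namely, to an odd Gaussian Free Field on a branched double cover of the surface plus an independent discrete Gaussian harmonic form with an explicit shift. For bipartite graphs this is the usual compactified free field, obtained without Temperleyan, genericity, or tightness assumptions. The proof uses no theta functions: both components of the limit are forced by a symmetry of the limiting spectra of Kasteleyn matrices.
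\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Let $\GG$ be a finite graph embedded in a closed oriented surface $\Sigma$ so that all faces are discs. A \emph{dimer cover} of $\GG$ is a set $\DD$ of edges that contains each vertex exactly once, and we choose $\DD$ uniformly at random. When $\GG$ is bipartite, $\DD$ can be viewed as a unit flow from white vertices to black ones. Subtracting a reference flow with the same divergence leaves a divergence-free flow, whose local primitive is Thurston's \emph{height function} $h$. Globally, only the closed $1$-form $dh$ is defined. It is expected to converge to the \emph{compactified free field}: the exact part of $dh$ should become the gradient of the Gaussian Free Field (GFF), and the harmonic part, called the \emph{instanton component}, an independent discrete Gaussian vector.

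In the plane, convergence to the GFF was first proved by Kenyon \cite{Ken00,Ken01} for Temperleyan domains; see \cite{Hua26} for lozenge tilings of polygons and \cite{Nic25,BGG26} for domains with holes. On the torus, the instanton component was identified in \cite{BdT09,DG15,KSW16} and the whole field by Dub\'edat \cite{Dub15}. In higher genus, the relation with free field theory was tested numerically in \cite{CSM02}, and Kasteleyn matrices were interpreted as discrete Dirac operators in \cite{Cim12}. Berestycki, Laslier, and Ray \cite{BLR24,BLR25} proved that the fluctuations have a universal limit for punctured Temperleyan graphs. The result closest to ours is due to Basok \cite{Bas23}. He treats a large class of bipartite graphs on flat surfaces of non-positive Euler characteristic, all of whose cone angles equal $4\pi$. He identifies the limit with the compactified free field assuming tightness and a moment bound, and he proves these for generic surfaces.

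Our starting point is the paper \cite{CD26} of Chelkak and Deiman. Working on a cylinder, they showed that the discrete Gaussian law follows from the structure of the limiting correlations even though the limit of the inverse Kasteleyn matrix is not explicit. Basok \cite{Bas25} extended this to all Riemann surfaces. In that generality, the convergence of the inverse Kasteleyn matrix and the regularity of correlations at cone points are hypotheses, and in positive genus the conclusion describes a signed measure rather than the dimer measure itself.

None of these results applies to an example as simple as domino tilings of the surface of a large cube, and there are three reasons for this. First, the graph is \emph{not bipartite}. A loop around a corner of the cube exchanges the colors and reverses the sign of $dh$, so the usual compactified free field cannot be the limit. Second, the Dirac operator on a cone has many closed extensions. One has to understand which of them the lattice selects, and to exclude zero modes that concentrate at the apex. Third, on a surface of genus $g$ the measure is a signed sum of $4^g$ Pfaffians, and some of the limiting operators are not invertible.

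In this paper we find the scaling limit for the square and honeycomb lattices on \emph{all} closed oriented surfaces with finitely many cone points. The limit lives on the double cover $\tS\to\Sigma$ on which the graph becomes bipartite, and its instanton component takes values in a shifted lattice of odd harmonic forms. In conformal field theory such fields are the twisted sectors of the $\Z_2$-orbifold of the compactified boson; see \cite{DVV88}. As far as we know, the convergence of dimer heights to these fields has not been proved before. The bipartite case of our theorem overlaps with \cite{Dub15,Bas23}, which allow more general graphs, but it needs no restriction on the cone angles, the genus, or the conformal type.

We use the idea of \cite{Dub15,Bas23} to encode the law of $dh$ by Kasteleyn matrices with slowly varying weights. However, in the spirit of \cite{CD26}, we never compute their inverses or determinants. We show that, up to an explicit Gaussian factor, the limit of the determinant depends only on the \emph{spectrum} of a Dirac operator. This spectrum has a symmetry that is absent on the lattice, and the symmetry determines the limiting measure. In physics this mechanism is known as the chiral anomaly; see \cite{Fuj79}.

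\subsection{Setup and convergence of the Kasteleyn operators}
Fix $p\in\{3,4\}$, a closed connected oriented surface $\Sigma$, and a finite set $\VV\subset\Sigma$, and put $\Sigma':=\Sigma\smallsetminus\VV$. Let $\gm$ be a flat metric on $\Sigma'$ with conical singularities at the points $v\in\VV$, of angles
\[
\Theta_v=n_v\cdot\tfrac{p-2}{p}\pi,\qquad n_v\in\{1,2,3,\dots\}.
\]
We call $v$ \emph{even} or \emph{odd} according to the parity of $n_v$. Along a sequence $\delta\to0$, let $\gm_\delta$ be flat metrics on $\Sigma'$ such that
\begin{itemize}
\item $\gm_\delta=\gm$ in a fixed neighborhood of $\VV$, and $\gm_\delta\to\gm$ with all derivatives;
\item $(\Sigma,\gm_\delta)$ is glued edge to edge from an even number of regular $p$-gons (\emph{tiles}) of inradius $\frac12\delta$, and the points of $\VV$ are corners of tiles.
\end{itemize}
Let $\GG_\delta$ be the graph whose vertices are the centers of tiles and whose edges, of length $\delta$, cross the sides of tiles. Its dimer covers are lozenge tilings of $\Sigma$ if $p=3$ and domino tilings if $p=4$.

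\begin{rema}
For the basic example, take any closed oriented surface glued from unit squares or equilateral triangles and divide each of them into $n^2$ congruent pieces, keeping the total number of pieces even. Then $\gm_\delta=\gm$. Variable metrics also allow, for instance, fullerenes ($p=3$, $\Sigma$ a sphere, twelve points with $n_v=5$) whose shapes converge to a nondegenerate limit.
\end{rema}

Near each point of $\Sigma'$ the tiles have two checkerboard colorings. These form a double cover of $\Sigma'$, which extends to a double cover $\tS\to\Sigma$ branched at the odd cone points. There are finitely many such covers, so after splitting the sequence we may assume that $\tS$ does not depend on $\delta$. We give $\tS$ the complex structure of $\gm$, write $\tS'$ for the preimage of $\Sigma'$, and write $\sigma$ for the involution that exchanges the sheets. The lift of $\GG_\delta$ to $\tS$ is bipartite, and $\sigma$ exchanges its colors. The surface $\tS$ is disconnected exactly when $\GG_\delta$ is bipartite.

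A function or form $\alpha$ on $\tS$ is \emph{odd} if $\sigma^*\alpha=-\alpha$. For odd $1$-forms we set $\langle\alpha,\alpha'\rangle:=\int_\Sigma\alpha\wedge*\alpha'$, where $*dx=dy$ and the integral is over $\Sigma$, not over $\tS$. Let $\AA$ be the space of smooth real odd $1$-forms with compact support in $\tS'$. For $\alpha\in\AA$ and an edge $e$ of $\GG_\delta$, let $\alpha(e)$ be the integral of $\alpha$ along either lift of $e$, from the white end to the black one. The \emph{height form} $dh_\delta$ of a dimer cover $\DD$ is the odd current defined by
\begin{equation}\label{eq:X}
\int_\Sigma\alpha\wedge dh_\delta\;=\;X_\DD(\alpha)\;:=\;\sum_e\big(\1[e\in\DD]-\tfrac1p\big)\alpha(e),\qquad\alpha\in\AA .
\end{equation}
Locally, this is the derivative of the usual height function with the reference flow $1/p$.

A \emph{Kasteleyn orientation} is an antisymmetric function $K=\pm1$ on oriented edges whose counterclockwise product around each face is $-1$. We use the following results of \cite{CR07}. Such an orientation $K_0$ exists because the number of vertices is even. Up to sign changes at vertices, all Kasteleyn orientations $K_s$ are obtained by multiplying $K_0$ by sign cocycles that represent the classes $s\in H^1(\Sigma;\Z_2)$. For $\alpha\in\AA$, define an antisymmetric matrix by $K_{s,\alpha}(x,y):=K_s(x,y)e^{\alpha(xy)}$; parallel edges are added up and loops contribute zero. Then
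\begin{equation}\label{eq:Zs}
\ZZ_{s,\delta}(\alpha):=e^{-\frac1p\sum_e\alpha(e)}\Pf K_{s,\alpha}=\sum_\DD\varsigma_s(\DD)e^{X_\DD(\alpha)},\qquad\varsigma_s(\DD)=\pm1.
\end{equation}
If $[\DD+\DD']\in H_1(\Sigma;\Z_2)$ is the class of the symmetric difference of two covers, then
\begin{equation}\label{eq:signs}
\varsigma_s(\DD)\varsigma_s(\DD')=(-1)^{s[\DD+\DD']}\varsigma_0(\DD)\varsigma_0(\DD'),\qquad
\varsigma_0(\DD)=\varsigma_0(\DD')\ \text{ if }\ [\DD+\DD']=0.
\end{equation}

Our first two results describe the limits of these matrices and of their Pfaffians.

\begin{thrm}\label{thm:spectra}
Each sequence $\delta\to0$ has a subsequence along which the following holds.

\noindent\textup{(i)} For all $s$ and $\alpha\in\AA$ there is a skew-adjoint Dirac operator $T_{s,\alpha}$ with compact resolvent such that, for each $j$, the $j$th smallest singular value of $\delta^{-1}K_{s,\alpha}$ converges to that of $T_{s,\alpha}$.

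\noindent\textup{(ii)} Let $b$ be a smooth real closed $1$-form on $\tS$ with integer periods and compact support in $\tS'$, and let $\beta:=b-\sigma^*b$. There is a class $s_b\in H^1(\Sigma;\Z_2)$, equal to zero if $b$ is exact, such that $T_{s,\alpha}$ and $T_{s+s_b,\,\alpha-\pi*\beta}$ are orthogonally equivalent for all $s$ and $\alpha$.

\noindent\textup{(iii)} At least one of the operators $T_{s,\alpha}$ is invertible.
\end{thrm}

\begin{thrm}\label{thm:pfaffians}
Along the same subsequence, there are constants $N_\delta>0$ such that
\begin{equation}\label{eq:Q}
\big(N_\delta^{-1}\ZZ_{s,\delta}(\alpha)\big)^2\ \longrightarrow\ Q_s(\alpha)=e^{\|\alpha\|^2/\pi}\,\mathfrak D(T_{s,\alpha})\qquad\text{for all $s$ and $\alpha\in\AA$},
\end{equation}
where $\mathfrak D(T)\in[0,\infty)$ depends only on the singular values of $T$ and is positive if and only if $T$ is invertible.
\end{thrm}

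\subsection{Convergence of the height function}
Let $\HH$ be the space of real odd harmonic $1$-forms on the compact surface $\tS$, and let
\[
\Lambda:=\{b-\sigma^*b:\ b\text{ is a harmonic form on $\tS$ with integer periods}\},
\]
which is a lattice of full rank in $\HH$. The white-to-black flow $\1[e\in\DD]-\frac1p$ is a real $1$-cycle $\omega_\DD$ on $\tS$ with $\sigma_*\omega_\DD=-\omega_\DD$. Its Poincar\'e dual $\psi(\DD)\in\HH$ is the \emph{instanton component} of $\DD$:
\begin{equation}\label{eq:psi}
X_\DD(\alpha)=\int_\Sigma\alpha\wedge\psi(\DD)=\langle*\alpha,\psi(\DD)\rangle\qquad\text{for all closed }\alpha\in\AA.
\end{equation}
Two covers differ along cycles of even length, and these lift to closed loops in $\tS$. Hence all $\psi(\DD)$ lie in one coset $\psi_0+\Lambda$, which can be read off from any single cover. Since $p\,\psi(\DD)$ is odd and has integer periods, $2p\,\psi_0\in\Lambda$. Thus only finitely many cosets can occur.

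Let $\Pi$ be the orthogonal projection of odd $L^2$ forms onto exact ones. The \emph{odd Gaussian Free Field} is $\mathrm{GFF}^-:=2^{-1/2}(\phi-\sigma^*\phi)$, where $\phi$ is the GFF on $\tS$. Equivalently, $\langle\theta,d\,\mathrm{GFF}^-\rangle$ is a centered Gaussian variable of variance $\|\Pi\theta\|^2$ for each smooth odd form $\theta$. We now state our main result.

\begin{thrm}\label{thm:main}
The graphs $\GG_\delta$ have dimer covers for all small $\delta$. Along each sequence on which the coset $\psi_0+\Lambda$ is constant, the following holds for a uniformly random cover $\DD$.

\noindent\textup{(i)} The instanton component $\psi(\DD)$ converges in law to the discrete Gaussian form $\Psi$ given by
\[
\P[\Psi=\psi]\ \propto\ \exp\big(-\tfrac\pi2\|\psi\|^2\big),\qquad\psi\in\psi_0+\Lambda.
\]
\noindent\textup{(ii)} We have $dh_\delta\to\pi^{-1/2}\,d\,\mathrm{GFF}^-+\Psi$, where the two terms are independent. More precisely,
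\begin{equation}\label{eq:main}
\E\exp\Big(\int_\Sigma\alpha\wedge dh_\delta\Big)\ \longrightarrow\ \exp\Big(\frac{\|\Pi{*\alpha}\|^2}{2\pi}\Big)\cdot\E\exp\Big(\int_\Sigma\alpha\wedge\Psi\Big)\qquad\text{for all }\alpha\in\AA.
\end{equation}
In particular, all finite-dimensional distributions and all moments converge.
\end{thrm}

\begin{rema}
(i) No centering is needed in \eqref{eq:main}. Given the coset, the limit depends only on the conformal type of the cover $\tS\to\Sigma$. In particular, even cone points leave no trace, whatever their angles are. If $\GG_\delta$ is bipartite, then $\mathrm{GFF}^-$ is the GFF on $\Sigma$ and $\Lambda=H^1(\Sigma;\Z)$.

\smallskip\noindent(ii) Consider the surface of the $n\times n\times n$ cube with $n$ even. Then $\tS$ is the genus $3$ curve $y^2=x^8+14x^4+1$ and $\Lambda=2H^1(\tS;\Z)$. The tilings made of $2\times2$ blocks differ by local flips. Their average flow is a sum of circulations $\pm\frac14$ around the midpoints of the sides of the blocks, so $\psi_0=0$. Hence $\Psi=2b$, where $b\in H^1(\tS;\Z)\cong\Z^6$ has weight $\exp(-\pi\int_{\tS}b\wedge*b)$. The height change along a path between two corners of the cube is half a period of $\psi(\DD)$, so it converges in law without normalization. For fullerenes, $\tS$ is hyperelliptic of genus $5$ and $\Lambda\cong\Z^{10}$.

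\smallskip\noindent(iii) We treat only uniform weights, and we do not consider boundaries, non-orientable surfaces, or cone points that collide as $\delta\to0$.
\end{rema}

\subsection*{Organization of the paper}
Section~\ref{sec:local} introduces the Dirac operators and collects estimates away from the cone points. The cones are treated in Section~\ref{sec:cones}, whose key statement is a Liouville theorem for discrete holomorphic functions. Theorem~\ref{thm:spectra} is proved in Section~\ref{sec:spectra}. In Section~\ref{sec:massive} we extract the Gaussian factor in \eqref{eq:Q} from determinants with a large mass, which gives Theorem~\ref{thm:pfaffians} in Section~\ref{sec:pfaffians}. We return from Pfaffians to probabilities in Section~\ref{sec:signs}, split off the GFF in Section~\ref{sec:gff}, and prove Theorem~\ref{thm:main} in Section~\ref{sec:final}.

\section{Proofs of Theorem~\ref{thm:spectra} and Theorem~\ref{thm:pfaffians}}

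Throughout the paper, $\delta$ is small, and the constants $c,C>0$ do not depend on $\delta$ but may depend on the surface and on $\alpha$. When $s$ is fixed, we write $K=K_{s,0}$, $T_\delta=\delta^{-1}K$, and $T_{\delta,\alpha}=\delta^{-1}K_{s,\alpha}$. Note that $\|T_{\delta,\alpha}-T_\delta\|\le C$. For a real function $F$ on vertices and a set $A\subset\Sigma$, let $\|F\|_A^2$ be the area of a tile times $\sum_{x\in A}F(x)^2$, and let $\|F\|:=\|F\|_\Sigma$.

We use one fact about the full-plane square and honeycomb lattices; see \cite{Ken02}. Their Kasteleyn matrices have real inverses $K_\C^{-1}$ such that
\begin{equation}\label{eq:plane}
K_\C^{-1}(y,x)=O\Big(\frac{\delta}{\delta+|x-y|}\Big),\qquad K(x,y)K_\C^{-1}(y,x)=\frac1p\quad\text{for }x\sim y.
\end{equation}

\subsection{Discrete holomorphicity and spinors}\label{sec:local}
Let $\UU$ be the universal cover of $\Sigma'$. Lift the tiling and the orientation $K$ to $\UU$, and fix a coloring $c(x)\in\{\bullet,\circ\}$ of the lifted tiles. Let $z:\UU\to\C$ be a developing map of $\gm_\delta$, normalized so that it converges as $\delta\to0$. For adjacent vertices put $e_{xy}:=\delta^{-1}(z(y)-z(x))$. Then $\sum_{y\sim x}e_{xy}=\sum_{y\sim x}e_{xy}^2=0$. As in \cite{CLR23}, we look for unimodular numbers $\eta_x$ such that
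\begin{equation}\label{eq:eta}
K(x,y)=\eta_x\eta_ye_{xy}\qquad\text{for all }x\sim y.
\end{equation}
This relation propagates $\eta$ along paths. Suppose that $x_0,\dots,x_{jn}$ runs $j$ times counterclockwise around a face of degree $n$ and total angle $\Theta$, where $jn$ is even. The direction of the path turns by $\Theta/n$ at each step, and the product of the $K(x_l,x_{l+1})$ equals $(-1)^j$. The alternating product of the relations \eqref{eq:eta} therefore gives
\begin{equation}\label{eq:monodromy}
\eta_{x_{jn}}=(-1)^je^{-ij\Theta/2}\,\eta_{x_0}.
\end{equation}
For a face with $\Theta=2\pi$ this factor is $1$, so $\eta$ is well defined on $\UU$. By \eqref{eq:eta}, $\eta_y^2=\cc\eta_x^{\,2}\cc e_{xy}^{\,2}$ and hence $\sum_{y\sim x}\eta_y^2=0$. The equation $KF(x)=0$ becomes the discrete Cauchy--Riemann equation $\sum_{y\sim x}e_{xy}\eta_yF(y)=0$.

A deck transformation $\gamma$ multiplies $dz$ by a unimodular constant $\rho(\gamma)$. By \eqref{eq:eta}, we have $\eta_{\gamma x}=\theta^{c(x)}(\gamma)\eta_x$ with constants satisfying $\theta^\bullet(\gamma)\theta^\circ(\gamma)\rho(\gamma)=1$. We pass to a subsequence along which all these multipliers converge. A \emph{spinor} is a pair $f=(f^\bullet,f^\circ)$ of complex functions on $\UU$ such that
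\[
f^{\gamma(c)}\circ\gamma=\theta^c(\gamma)f^c\qquad\text{for all $\gamma$ and $c\in\{\bullet,\circ\}$},
\]
where we use the limiting multipliers and $\gamma(c)$ is the image of the color $c$. Equivalently, $f$ is a section of a flat Hermitian line bundle over $\tS'$, and $f^\bullet,f^\circ$ are its values on the two sheets. Replacing $s$ with $s+s'$ multiplies both $\theta^c(\gamma)$ by $(-1)^{s'(\gamma)}$. Square-integrable spinors form a real Hilbert space with the scalar product
\[
\langle f,g\rangle:=\tfrac14\Re\int_\Sigma\big(f^\bullet\cc{g^\bullet}+f^\circ\cc{g^\circ}\,\big).
\]

For a smooth spinor $f$ with compact support in $\Sigma'$, define $J_\delta f(x):=\Re[\cc\eta_xf^{c(x)}(x)]$. Here $f$ is first split by a fixed partition of unity into pieces supported in small discs, and a lift of each disc to $\UU$ is fixed. Another choice changes $J_\delta f$ by $o(1)$. Since $\eta^2$ averages to zero, $\langle J_\delta f,J_\delta g\rangle\to\langle f,g\rangle$. Write $\alpha=a\,dz+\cc a\,d\cc z$ on the sheet given by our coloring. Taylor's formula and \eqref{eq:eta} give $T_{\delta,\alpha}J_\delta f=J_\delta T_\alpha f+o(1)$ uniformly, where
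\begin{equation}\label{eq:T}
(T_\alpha f)^\circ:=p\,\cc{(\partial_{\cc z}+\cc a)f^\bullet},\qquad(T_\alpha f)^\bullet:=p\,\cc{(\partial_{\cc z}-\cc a)f^\circ}.
\end{equation}
We write $T:=T_0$. On $\tS'$, the equation $T_\alpha f=0$ reads $(\dbar+\alpha^{0,1})f=0$.

We say that $F_\delta\to f$ \emph{weakly} if $\|F_\delta\|$ is bounded and $\langle F_\delta,J_\delta g\rangle\to\langle f,g\rangle$ for all smooth compactly supported $g$. The convergence is \emph{strong} if also $\|F_\delta\|\to\|f\|$. These notions have the usual properties, cf.~\cite{KS03}: bounded sequences have weakly convergent subsequences, each $f$ is a strong limit, and scalar products of a weakly and a strongly convergent sequence converge.

\begin{lmma}\label{lem:local}
Let $B\subset\Sigma'$ be an embedded flat disc of radius $r$, and let $B'$ be the concentric disc of radius $\frac12r$.

\noindent\textup{(i)} If $KF=0$ in $B$, then $|F|\le Cr^{-1}\|F\|_B$ in $B'$.

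\noindent\textup{(ii)} For each $\kappa>0$, we have $\|F\|_{B'}\le\kappa(\|F\|_B+r\|T_\delta F\|_B)$ on a subspace whose codimension is bounded in terms of $\kappa$ only.

\noindent\textup{(iii)} If $B$ is fixed and $\|F_\delta\|_B+\|T_\delta F_\delta\|_B$ is bounded as $\delta\to0$, then a subsequence of $F_\delta$ converges strongly in $B'$.
\end{lmma}

\begin{proof}
We may work in the plane and assume that $F$ is supported on black vertices. Let $\chi$ be a cutoff supported in $B$, equal to $1$ on the concentric disc of radius $\frac34r$, with gradient $O(r^{-1})$. Item (i) follows from \eqref{eq:plane} and the identity $\chi F=K_\C^{-1}[K,\chi]F$.

Let $e_1,\dots,e_p$ be the directions of the edges at a white vertex $w$, and let $G:=\eta F$. Then $\cc\eta_wKF(w)=\sum_je_jG(w+\delta e_j)$ is a convolution with the symbol
\begin{equation}\label{eq:P}
P(k)=\textstyle\sum_{j=1}^pe_j\exp(i\,k\cdot e_j),\qquad k\in\R^2.
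\end{equation}
On the torus dual to the lattice of color-preserving translations, $|P|$ has exactly two zeros $k_0$, and $|P(k)|\sim\frac p2|k-k_0|$ near each of them. They correspond to the functions $G=1$ and $G=\eta^2$. By Plancherel's theorem, each finite-range convolution that annihilates these two functions is bounded in norm by $C\|KF\|$ when applied to a finitely supported $G=\eta F$. Put $f_F(w):=\frac2p\sum_{y\sim w}G(y)$. This bound applies to the differences of $f_F$ at nearest white vertices, and also, for $x\sim w$, to
\[
\eta_x\big(F(x)-\Re[\cc\eta_xf_F(w)]\big)=G(x)-\tfrac1p\textstyle\sum_{y\sim w}(1+\eta_x^2\cc\eta_y^{\,2})G(y).
\]
Using it for $\chi F$ and writing $\nabla$ for difference quotients, we get
\[
\|\nabla f_{\chi F}\|+\delta^{-1}\big\|\chi F-\Re[\cc\eta f_{\chi F}]\big\|\le C\big(\|T_\delta F\|_B+r^{-1}\|F\|_B\big).
\]
Item (iii) now follows from Rellich's theorem. For (ii), cover $B'$ by discs of radius $c\kappa r$ with bounded overlap, require $f_{\chi F}$ to have mean zero in each of them, and apply the Poincar\'e inequality. If $\kappa r\le C\delta$, simply require $F=0$ in $B'$.
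\end{proof}

\subsection{Discrete holomorphic functions on cones}\label{sec:cones}
Fix $0<\varepsilon<\frac14$ such that $2\varepsilon\Theta_v<\pi$ for all $v\in\VV$, and set
\[
\lambda_v:=-\tfrac12+\varepsilon\ \ \text{if $v$ is even},\qquad\lambda_v:=-\tfrac12-\varepsilon\ \ \text{if $v$ is odd}.
\]
In this section we fix $v$, drop it from the notation, and write $\varrho$ for the distance to $v$. The next lemma excludes zero modes localized at the apex. Its proof pairs a solution with the discrete exponentials of Mercat and Kenyon (see \cite{Ken02}), which gives a lattice analogue of the Sommerfeld transform from diffraction theory.

\begin{lmma}\label{lem:liouville}
Consider the infinite cone of angle $\Theta$, tiled with $\delta=1$ and equipped with a Kasteleyn orientation $K$. If $KF=0$ everywhere and $F=O(\varrho^\lambda)$, then $F=0$.
\end{lmma}

\begin{proof}
Lift $F$ to the universal cover of the punctured cone, and develop this cover onto the plane with the apex at the origin. By symmetry between the colors, it is enough to show that $G:=\eta F$ vanishes on black tiles.

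For $\zeta\in\C$ define a function $E_\zeta$ on the corners of tiles as follows. Set $E_\zeta(0)=1$. If $yy'$ is a side of a white tile with center $w$, and $u,u'$ are the unit vectors pointing from $w$ to $y,y'$, then
\begin{equation}\label{eq:exp}
E_\zeta(y')=\frac{\zeta-u'}{\zeta-u}\,E_\zeta(y).
\end{equation}
These factors telescope around white tiles. They also telescope around black tiles, because the center $x$ of the adjacent black tile satisfies $y-w=x-y'$ and $y'-w=x-y$. Hence $E_\zeta$ is well defined. Assign the number $G(x)(E_\zeta(y')-E_\zeta(y))$ to the oriented side $yy'$, and call the resulting $1$-form $G\,dE_\zeta$. Its sum around a black tile is clearly zero. On a white tile, $E_\zeta(y')-E_\zeta(y)$ is a constant multiple of $y'-y$, and hence of $e_{wx}$. So the sum around this tile is a multiple of $KF(w)=0$. Thus $G\,dE_\zeta$ is closed.

If the side $yy'$ has direction $d$, then $u'$ is the mirror image of $u$ in the boundary of the half-plane $H_d:=\{\Re(\zeta\cc d)>0\}$, and $u'\in H_d$. Hence the factor in \eqref{eq:exp} is holomorphic and of modulus less than $1$ in $H_d$. For each lattice ray $L_\theta$ that leaves the apex at an angle $\theta\in\R$, define
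\[
\Phi(\omega):=e^{\omega/2}\int_{L_\theta}G\,dE_{\zeta},\qquad\zeta=e^\omega,\quad|\Im\omega-\theta|<\tfrac\pi2.
\]
Let $d,d'$ be the directions of two consecutive rays. Each corner in the sector between them is reached from the apex by steps in the directions $d$ and $d'$. Hence $E_\zeta$ decays exponentially in this sector if $\zeta\in H_d\cap H_{d'}$, and the two integrals agree. Therefore, $\Phi$ is an entire function.

Suppose that $|\Im\omega-\theta|\le\frac\pi4$, and put $\tau:=|\zeta|(1+|\zeta|)^{-2}$. Along $L_\theta$, the factors in \eqref{eq:exp} have modulus at most $1-c\tau$, and $|E_\zeta(y')-E_\zeta(y)|\le C(1+|\zeta|)^{-1}|E_\zeta(y)|$. Since these strips cover $\C$, we obtain
\begin{equation}\label{eq:Phi}
|\Phi(\omega)|\le C\tau^{1/2}\sum_{l\ge1}l^\lambda e^{-c\tau l}\le C\tau^{-1/2-\lambda}\le Ce^{(\lambda+1/2)|\Re\omega|},\qquad\omega\in\C.
\end{equation}
Color-preserving rotations of the lattice about the origin do not change $E_\zeta(y)$ when applied to both $\zeta$ and $y$. Together with \eqref{eq:monodromy}, this gives $\Phi(\omega+2i\Theta)=\Phi(\omega)$, and also $\Phi(\omega+i\Theta)=-\Phi(\omega)$ if $v$ is even. Thus $\Phi$ is a Laurent series in $e^{\pi\omega/\Theta}$. By \eqref{eq:Phi} and $\varepsilon<\pi/\Theta$, it is constant. The constant vanishes by antiperiodicity if $v$ is even, and by \eqref{eq:Phi} if $v$ is odd.

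It remains to invert the transform. Let $y_0,y_1,\dots$ be any lattice ray of direction $d$, let $x_l$ be the black tile adjacent to $y_ly_{l+1}$, and suppose that the integral of $G\,dE_\zeta$ along this ray vanishes on an open subset of $H_d$. With the notation of \eqref{eq:exp}, this means that
\[
\sum_{l\ge0}G(x_l)\,\frac{u_l-u_l'}{\zeta-u_l}\prod_{j<l}\frac{\zeta-u_j'}{\zeta-u_j}=0\qquad\text{for all }\zeta\in H_d.
\]
Setting $\zeta=u_0'$ gives $G(x_0)=0$. Dividing by the first factor of the product and repeating, we get $G(x_l)=0$ for all $l$. Hence $G\,dE_\zeta$ vanishes on every side that belongs to a ray $L_\theta$. Now take the sector spanned by $d$ and $d'$. By closedness, the integral also vanishes for $\zeta\in H_d\cap H_{d'}$ along each ray of direction $d$ that starts on the boundary ray of direction $d'$. Every black tile of the sector has a side on such a ray, so $G=0$.
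\end{proof}

Fix $r_0>0$ such that, for each cone point, $\{\varrho<8r_0\}$ is a cone disc on which $\gm_\delta=\gm$. Let $A_r:=\{r\le\varrho<2r\}$. A rescaling argument turns Lemma~\ref{lem:liouville} into a uniform estimate.

\begin{prop}\label{prop:cone}
For all functions $F$ on $\GG_\delta$ we have
\begin{equation}\label{eq:cone}
\sup_{r\le r_0}r^{-1-\lambda}\|F\|_{A_r}\ \le\ C\Big(\sup_{r\le r_0}r^{-\lambda}\|T_\delta F\|_{A_r}+\|F\|\Big).
\end{equation}
In particular, since $\lambda<0$,
\begin{equation}\label{eq:noconc}
\|F\|_{\{\varrho<r\}}\le Cr^{1+\lambda}\big(\|F\|+\|T_\delta F\|\big),\qquad r\le r_0.
\end{equation}
\end{prop}

\begin{proof}
Otherwise, there is a sequence along which the left-hand side of \eqref{eq:cone} equals $1$ and the expression in parentheses tends to $0$. Choose radii $r_*$ with $r_*^{-1-\lambda}\|F\|_{A_{r_*}}\ge\frac12$. Since $\|F\|\to0$, we have $r_*\to0$. Dilate the cone by $r_*^{-1}$ and multiply $F$ by $r_*^{-\lambda}$. The new mesh size $\delta'=\delta/r_*$ is bounded because $A_{r_*}$ contains a vertex. The new functions satisfy
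\[
\|F\|_{A_1}\ge\tfrac12,\qquad\|F\|_{A_r}\le r^{1+\lambda},\qquad\|T_{\delta'}F\|_{A_r}\le o(1)\,r^\lambda\qquad\text{for }r\le r_0/r_*.
\]
Suppose first that $\delta'$ has a positive limit along a subsequence. A pointwise limit of $F$ is then a nonzero solution of $KF=0$ on the infinite cone. It is $O(\varrho^\lambda)$ by Lemma~\ref{lem:local}(i), which contradicts Lemma~\ref{lem:liouville}.

If $\delta'\to0$, then Lemma~\ref{lem:local}(iii) gives a nonzero holomorphic spinor $f$ on the punctured infinite cone such that $\|f\|_{A_r}\le r^{1+\lambda}$ for all $r>0$. By \eqref{eq:monodromy}, each component of $f$ is a series $\sum_{j\in\Z}a_jz^{\pi j/\Theta-1/2}$. Hence $|a_j|r^{\pi j/\Theta}\le Cr^{\lambda+1/2}$ for all $r>0$. Since $\lambda+\frac12=\pm\varepsilon$ is not a multiple of $\pi/\Theta$, all $a_j$ vanish. This is again a contradiction.
\end{proof}

\begin{corl}\label{cor:weyl}
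For each $t\ge1$, the matrix $T_{\delta,\alpha}$ has at most $Ct^2$ singular values in $[0,t]$.
\end{corl}

\begin{proof}
We may assume that $\alpha=0$. Let $\|T_\delta F\|\le t\|F\|$. By \eqref{eq:noconc} and $1+\lambda>\frac14$, the discs of radius $ct^{-4}$ around the cone points carry at most a quarter of $\|F\|^2$. Cover the rest of $\Sigma$ by $O(t^2)$ discs $B'$ as in Lemma~\ref{lem:local}, with radii comparable to $\min\{t^{-1},\dist(B',\VV)\}$, so that the doubled discs have bounded overlap. By Lemma~\ref{lem:local}(ii) with a small fixed $\kappa$, there are $O(t^2)$ linear conditions under which these discs also carry at most a quarter of $\|F\|^2$. These conditions therefore force $F=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spectra}}\label{sec:spectra}

\begin{proof}[Proof of item \textup{(i)}]
Lemma~\ref{lem:local}(iii) and \eqref{eq:noconc} give the following compactness property.
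\begin{itemize}
\item[$(\star)$] If $\|F_\delta\|+\|T_\delta F_\delta\|$ is bounded, then along a subsequence $F_\delta\to f$ strongly and $T_\delta F_\delta\to Tf$ weakly, where $Tf$ is understood in the sense of distributions on $\Sigma'$.
\end{itemize}
The weak limit here is identified by testing against $J_\delta g$ and using antisymmetry.

The matrices $(1\pm T_\delta)^{-1}$ are contractions, and they are transposes of each other. By $(\star)$ and a diagonal argument, there are a subsequence, common to all $s$, and contractions $R_\pm$ such that $(1\pm T_\delta)^{-1}g_\delta\to R_\pm g$ strongly whenever $g_\delta\to g$ strongly. Clearly, $R_-=R_+^*$. By duality, the same implication holds with weak convergence on both sides. Since $(1\pm T)R_\pm g=g$, the operators $R_\pm$ are injective.

Define $\Dom T$ to be the range of $R_+$. Each $f\in\Dom T$ is a strong limit of functions $F_\delta$ such that $T_\delta F_\delta\to Tf$ strongly. Hence $T$ is skew-symmetric on this domain. Conversely, each limit $f$ in $(\star)$ belongs to $\Dom T$, because $F_\delta=(1+T_\delta)^{-1}(1+T_\delta)F_\delta$ converges weakly to $R_+(1+T)f$. In particular, $\Dom T$ contains the range of $R_-$. Thus both operators $1\pm T$ are onto, and $T$ is skew-adjoint.

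Define $T_{s,\alpha}$ by \eqref{eq:T} on the same domain. The perturbations $T_{\delta,\alpha}-T_\delta$ are uniformly bounded and converge on smooth spinors, so both approximation properties remain true for $T_{s,\alpha}$. Let $t_j$ denote the min--max values of $\|T_\alpha f\|/\|f\|$. Approximating a trial subspace gives $\limsup t_j(T_{\delta,\alpha})\le t_j(T_{s,\alpha})$. Applying $(\star)$ to the first $j$ orthonormal singular vectors gives $\liminf t_j(T_{\delta,\alpha})\ge t_j(T_{s,\alpha})$. By Corollary~\ref{cor:weyl}, $t_j(T_{s,\alpha})\to\infty$ as $j\to\infty$, so the resolvent is compact.
\end{proof}

We need only the following information about the domains.

\begin{lmma}\label{lem:domain}
A spinor belongs to $\Dom T$ if and only if it is locally $H^1$ in $\Sigma'$ and its germ at each $v\in\VV$ belongs to a certain real vector space. This space does not depend on $s$. If $v$ is even, it is invariant under multiplying $f^\bullet$ and $f^\circ$ by two arbitrary complex constants.
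\end{lmma}

\begin{proof}
The operator $T$ is closed and elliptic. Hence its domain consists of locally $H^1$ spinors and contains all compactly supported ones. The domain is the set of limits in $(\star)$, so it is stable under multiplication by smooth real cutoffs on $\Sigma$ that are constant near each cone point. This proves the first claim. The second holds because all $K_s$ agree on a cone disc up to sign changes at vertices.

Let $v$ be even, let $f\in\Dom T$ be supported near $v$, and let $\hat f:=(c_1f^\bullet,c_2f^\circ)$. Then $T\hat f\in L^2$. Let $\chi_r$ vanish for $\varrho\le r$, equal $1$ for $\varrho\ge2r$, and have gradient $O(r^{-1})$. For each $g\in\Dom T$ we have $\langle T(\chi_r\hat f),g\rangle+\langle\chi_r\hat f,Tg\rangle=0$. By \eqref{eq:noconc}, the term that contains the gradient of $\chi_r$ is at most $Cr^{-1}\|f\|_{A_r}\|g\|_{A_r}=O(r^{2\varepsilon})$. Letting $r\to0$, we see that $\hat f\in\Dom T^*=\Dom T$.
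\end{proof}

Let $\vartheta:\tS\to\C\smallsetminus\{0\}$ be smooth and locally constant near the preimage of $\VV$. The function $\vartheta\cdot\sigma^*\vartheta$ descends to $\Sigma$, and the monodromy of its square root is a class $s_\vartheta\in H^1(\Sigma;\Z_2)$. Put
\begin{equation}\label{eq:gauge}
u:=\vartheta\cdot(\vartheta\cdot\sigma^*\vartheta)^{-1/2},\qquad s':=s+s_\vartheta,\qquad(\alpha')^{0,1}:=\alpha^{0,1}-u^{-1}\dbar u.
\end{equation}
Since $u\cdot\sigma^*u=1$, the last formula defines a real form $\alpha'\in\AA$. The function $u$ equals $\pm1$ near odd cone points and is constant on each sheet near even ones. By Lemma~\ref{lem:domain}, multiplication by $u$ maps $\Dom T_{s,\alpha}$ onto $\Dom T_{s',\alpha'}$. Moreover,
\begin{equation}\label{eq:intertwine}
(\dbar+(\alpha')^{0,1})(uf)=u\,(\dbar+\alpha^{0,1})f.
\end{equation}

\begin{proof}[Proof of item \textup{(ii)}]
Take $\vartheta:=\exp(2\pi i\int b)$ and $s_b:=s_\vartheta$. If $b$ is exact, then $s_b=0$. We have $u^{-1}du=\pi i\beta$ and $(*\beta)^{0,1}=i\beta^{0,1}$, so $\alpha'=\alpha-\pi*\beta$. Since $|u|=1$, multiplication by $u$ is an isometry, and the values of $u$ on the two sheets are complex conjugate. Hence \eqref{eq:T} and \eqref{eq:intertwine} give $T_{s',\alpha'}(uf)=uT_{s,\alpha}f$.
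\end{proof}

\begin{proof}[Proof of item \textup{(iii)}]
We use elementary modifications of line bundles, as Mumford \cite{Mum71} did for Prym varieties. Choose $(s,\alpha)$ for which $E:=\ker T_{s,\alpha}$ has the smallest dimension, and suppose that $E\ne0$. Locally, elements of $E$ are holomorphic functions multiplied by a common smooth nonvanishing factor.

Assume first that $\tS$ is connected. The size of $T_{\delta,\alpha}$ is even, and so are the multiplicities of its nonzero singular values. By item (i), $\dim_\R E$ is even, and hence at least $2$. The ratio of two $\R$-independent elements of $E$ is a meromorphic function on $\tS'$ that is not a real constant. Hence there is $q\in\tS'$ such that the evaluation $f\mapsto f(\sigma q)$ maps $E$ onto $\C$.

Let $z$ be a flat coordinate on $\Sigma$ centered at the projection of $q$. Choose $\vartheta$ equal to $z$ near $q$, to $1/z$ near $\sigma q$, and to $1$ outside a topological disc in $\tS'$ that contains both points, and let it be smooth and nonvanishing elsewhere. Then $\vartheta\cdot\sigma^*\vartheta$ is smooth and nonvanishing. Hence \eqref{eq:gauge} still defines $s'$ and a smooth form $\alpha'\in\AA$, while $u$ now has a simple zero at $q$ and a simple pole at $\sigma q$.

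Let $f'\in\ker T_{s',\alpha'}$ and $g:=f'/u$. Then $g$ solves $T_\alpha g=0$ away from $q$, has at most a simple pole at $q$, and vanishes at $\sigma q$. If $\chi_r$ is a radial cutoff on $\Sigma$ that vanishes for $|z|\le r$ and equals $1$ outside $\{|z|<2r\}$, then $\chi_rg\in\Dom T_{s,\alpha}$. For each $f\in E$ we get
\begin{equation}\label{eq:residue}
0=\langle T_\alpha(\chi_rg),f\rangle=\frac p4\Re\int_\Sigma\partial_{\cc z}\chi_r\,(g^\bullet f^\circ+g^\circ f^\bullet)\ \underset{r\to0}{\longrightarrow}\ \frac{\pi p}{4}\Re\big[\Res_qg\cdot f(\sigma q)\big].
\end{equation}
Hence $g$ has no pole, so $g\in E$ and $g(\sigma q)=0$. Thus $\ker T_{s',\alpha'}$ embeds in a proper subspace of $E$, which contradicts minimality.

Now let $\tS$ be disconnected. All cone points are then even, so $E=E^\bullet\oplus E^\circ$ splits into two complex vector spaces, one for each sheet. The regular bipartite graph $\GG_\delta$ has equally many black and white vertices, so the black and white blocks of $T_{\delta,\alpha}^2$ are isospectral. The min--max argument from item (i) applies to each block and gives $\dim E^\bullet=\dim E^\circ>0$. Choose distinct points $q_1,q_2\in\Sigma'$ such that $E^\circ$ does not vanish identically at $q_1$ and $E^\bullet$ does not vanish identically at $q_2$. On the black sheet, take a function $u$ as above with a simple zero at $q_1$ and a simple pole at $q_2$. On the white sheet take its reciprocal. Put $s'=s$ and define $\alpha'$ by \eqref{eq:gauge}. For $f'\in\ker T_{s,\alpha'}$ and $g=f'/u$, the computation \eqref{eq:residue} with $f\in E^\circ$ removes the pole of $g^\bullet$ at $q_1$, and with $f\in E^\bullet$ it removes the pole of $g^\circ$ at $q_2$. Hence $g\in E$ and $g^\bullet(q_2)=0$, which gives the same contradiction.
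\end{proof}

\subsection{Massive determinants}\label{sec:massive}
For $\mu>0$, let
\[
L_{s,\alpha}(\mu):=\log\det(\delta^{-1}K_{s,\alpha}+\mu)=\tfrac12\textstyle\sum_j\log(t_j^2+\mu^2),
\]
where $t_j$ are the singular values of $\delta^{-1}K_{s,\alpha}$. For large $\mu$, the dependence of this quantity on $s$ and $\alpha$ is local and can be computed in the plane. In this section, $o(1)$ refers to $\delta\to0$ with $\mu$ fixed.

\begin{prop}\label{prop:massive}
For each $s$ and $\alpha\in\AA$ we have $\sum_e\alpha(e)=O(\delta)$ and, for all large enough $\mu$,
\[
L_{s,\alpha}(\mu)-L_{0,0}(\mu)=\pi^{-1}\|\alpha\|^2+O(\mu^{-1})+o(1).
\]
\end{prop}

\begin{proof}
\emph{Step 1: locality.} Let $R:=(T_\delta+\mu)^{-1}$ with $\mu\ge1$, and let $\|\cdot\|_q$ denote the Schatten norms. The size of $T_\delta$ is $O(\delta^{-2})$, so Corollary~\ref{cor:weyl} gives
\begin{equation}\label{eq:schatten}
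\|R\|\le\mu^{-1},\qquad\|R\|_1\le C\delta^{-1},\qquad\|R\|_2^2\le C\log\delta^{-1},\qquad\|R\|_q^q\le C\mu^{2-q}\ \ (q=3,4).
\end{equation}
Let $A,A'$ be fixed sets at a positive distance from each other. Choose Lipschitz cutoffs $\chi_1,\chi_2,\chi_3$ that vanish near $A$ and equal $1$ near $A'$, with $\chi_j=1$ near the support of $\chi_{j+1}$. The commutators $[T_\delta,\chi_j]$ are uniformly bounded, and $[R,\chi]=-R[T_\delta,\chi]R$. Hence
\begin{equation}\label{eq:offdiag}
\|\1_AR\1_{A'}\|_1=\big\|\1_AR[T_\delta,\chi_1]R[T_\delta,\chi_2]R[T_\delta,\chi_3]R\1_{A'}\big\|_1\le C\|R\|_4^4\le C\mu^{-2}.
\end{equation}
Let $T'$ be an antisymmetric nearest-neighbor operator, on $\GG_\delta$ or on the planar lattice, that coincides with $T_\delta$ in a fixed neighborhood of $A$, and let $R':=(T'+\mu)^{-1}$. If $\chi$ is supported in this neighborhood and equals $1$ near $A$, then $R\chi-\chi R'=-R[T_\delta,\chi]R'$. By \eqref{eq:offdiag},
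\begin{equation}\label{eq:compare}
\|\1_A(R-R')\1_A\|_1\le C\mu^{-3}.
\end{equation}

\emph{Step 2: dependence on $s$.} Partition $\Sigma$ into finitely many sets $A$, each compactly contained in a topological disc. On such a disc, $K_s$ and $K_0$ are conjugate by a diagonal matrix of signs. Since $\partial_\mu L_{s,0}=\tr R$, estimate \eqref{eq:compare} gives $\partial_\mu(L_{s,0}-L_{0,0})=O(\mu^{-3})$. For fixed $\delta$, the difference $L_{s,0}-L_{0,0}$ tends to zero as $\mu\to\infty$. Hence it is $O(\mu^{-2})$.

\emph{Step 3: expansion in $\alpha$.} Let $V:=T_{\delta,\alpha}-T_\delta$, and let $V_j$ have the entries $\delta^{-1}K(x,y)\alpha(xy)^j/j!$. Then $\|V_j\|=O(\delta^{j-1})$ and $\|V-V_1-V_2\|=O(\delta^2)$. For large $\mu$ we have $\|RV\|\le\frac12$. Using \eqref{eq:schatten}, we get
\begin{align}
L_{s,\alpha}(\mu)-L_{s,0}(\mu)&=\tr RV-\tfrac12\tr(RV)^2+O(\|RV\|_3^3)\notag\\
&=\tr RV_1+\big[\tr RV_2-\tfrac12\tr(RV_1)^2\big]+O(\mu^{-1})+o(1).\label{eq:expansion}
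\end{align}
The first term is linear in $\alpha$ and the bracket is quadratic. Split $\alpha$ into finitely many pieces with supports so small that any two of them are either at a positive distance or inside a common flat disc. By \eqref{eq:offdiag}, pairs of the first kind contribute $O(\mu^{-3})$ to the bracket, and they do not contribute to $\|\alpha\|^2$. In all other terms, \eqref{eq:compare} allows us to replace $R$ with the resolvent on the planar lattice. By polarization, it remains to evaluate the two terms in \eqref{eq:expansion} for a smooth compactly supported form $\alpha$ in the plane.

\emph{Step 4: the plane.} Let $\xi$ be the vector field dual to $\alpha$. For a white vertex $w$, let $a_j(w)$ be the value of $\alpha$ on the edge that leaves $w$ in the direction $e_j$. Taylor's formula gives
\[
a_j(w)=\delta\,\xi(w)\cdot e_j+O(\delta^2),\qquad\textstyle\sum_ja_j(w)=\frac p4\delta^2\operatorname{div}\xi(w)+O(\delta^3).
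\]
Since $\int\operatorname{div}\xi=0$, we get $\sum_e\alpha(e)=O(\delta)$. By a partition of unity, this proves the first claim of the proposition. The rotations and translations of the lattice act transitively on edges. Hence $\tr RV_1$ is a multiple of $\sum_e\alpha(e)$, with a coefficient that is bounded because $\|T_\delta R\|\le1$. Thus $\tr RV_1=o(1)$.

Put $m:=\mu\delta$. After conjugation by the diagonal matrix with the entries $\eta$ on white vertices and $\cc\eta$ on black ones, $K+m$ becomes a convolution. Its symbol is the $2\times2$ matrix with rows $(m,P)$ and $(-\cc P,m)$, where $P$ is given by \eqref{eq:P}. The inverse $\hat R(k)$ of this symbol satisfies $\|\hat R\|=(m^2+|P|^2)^{-1/2}$ and $\|\nabla\hat R\|\le C\|\hat R\|^2$. The bracket in \eqref{eq:expansion} is a translation-invariant quadratic form in $a=(a_j(w))$. It therefore equals
\[
\fint\big\langle M(k')\hat a(k'),\hat a(k')\big\rangle\,dk',
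\]
where $\fint$ is the average over the dual torus. The entries of the $p\times p$ matrix $M(k')$ are finite sums of averages over $k$. Each integrand is an exponential times either an entry of $\hat R(k)$ or a product of entries of $\hat R(k)$ and $\hat R(k+k')$. By H\"older's inequality,
\[
\|M\|\le C\fint\|\hat R\|^2\le C\log m^{-1},\qquad\|\nabla M\|\le C\fint\|\hat R\|^3\le Cm^{-1}.
\]
The $\ell^2$ norm of $a$ is $O(1)$, and that of its discrete differences is $O(\delta)$. Hence $\fint|k'||\hat a(k')|^2dk'=O(\delta)$, and replacing $M(k')$ with $M(0)$ costs $O(\delta/m)=O(\mu^{-1})$. After this replacement the bracket equals $\sum_w\langle M(0)a(w),a(w)\rangle$. Replacing $a_j(w)$ with $\delta\,\xi(w)\cdot e_j$ then costs $O(\delta\log m^{-1})=o(1)$.

Consider now the translation-invariant weights $\exp(\xi\cdot e_j)$ with a constant vector $\xi$. They replace $P(k)$ with $P(k-i\xi)$. Expanding the logarithm of the determinant of the symbol as in \eqref{eq:expansion}, we see that the form $M(0)$ evaluated at $(\xi\cdot e_j)_{j}$ is the quadratic Taylor term at $\xi=0$ of
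\[
\mathcal F_m(\xi):=\fint\log\big(m^2+|P(k-i\xi)|^2\big)\,dk.
\]
This function is invariant under rotation by $2\pi/p$, so its quadratic term is $\frac14\Delta\mathcal F_m(0)|\xi|^2$. Since $P$ is holomorphic in $k-i\xi\in\C^2$, we have
\[
(\Delta_k+\Delta_\xi)\log(m^2+|P|^2)=\frac{4m^2\big(|\partial_1P|^2+|\partial_2P|^2\big)}{(m^2+|P|^2)^2}.
\]
The term $\Delta_k$ integrates to zero over the torus. As $m\to0$, the right-hand side concentrates at the two zeros of $P$, and each of them contributes $\int_{\R^2}2p^2(1+\frac14p^2|k|^2)^{-2}dk=8\pi$. If $\delta^2S$ is the area per white vertex, then the dual torus has area $4\pi^2/S$. Hence $\Delta\mathcal F_m(0)\to4S/\pi$. The bracket in \eqref{eq:expansion} therefore equals
\[
\pi^{-1}\textstyle\sum_w\delta^2S\,|\xi(w)|^2+O(\mu^{-1})+o(1)=\pi^{-1}\|\alpha\|^2+O(\mu^{-1})+o(1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pfaffians}}\label{sec:pfaffians}
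We use a Pauli--Villars regularization. For an operator $T$ with singular values $t_j$, let
\[
W_\mu(T):=\prod_j\frac{t_j(t_j^2+2\mu^2)^{1/2}}{t_j^2+\mu^2}=\prod_j\Big(1-\frac{\mu^4}{(t_j^2+\mu^2)^2}\Big)^{1/2}.
\]
Then
\[
\det(\delta^{-1}K_{s,\alpha})=W_\mu(\delta^{-1}K_{s,\alpha})\,\exp\big(2L_{s,\alpha}(\mu)-L_{s,\alpha}(\sqrt2\mu)\big).
\]
By Corollary~\ref{cor:weyl}, the tails of the product are close to $1$ uniformly in $\delta$. Hence Theorem~\ref{thm:spectra}(i) gives $W_\mu(\delta^{-1}K_{s,\alpha})\to W_\mu(T_{s,\alpha})$. The limit is positive exactly when $T_{s,\alpha}$ is invertible.

Fix an invertible operator $T_*=T_{s_*,\alpha_*}$ given by Theorem~\ref{thm:spectra}(iii), and set
\begin{equation}\label{eq:N}
N_\delta:=e^{-\|\alpha_*\|^2/2\pi}\,|\ZZ_{s_*,\delta}(\alpha_*)|,
\end{equation}
which is positive for small $\delta$. By \eqref{eq:Zs} and Proposition~\ref{prop:massive}, for all large $\mu$,
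\[
\big(N_\delta^{-1}\ZZ_{s,\delta}(\alpha)\big)^2=\exp\big(\pi^{-1}\|\alpha\|^2+O(\mu^{-1})+o(1)\big)\Big(\frac{W_\mu(T_{s,\alpha})}{W_\mu(T_*)}+o(1)\Big).
\]
If $T_{s,\alpha}$ is not invertible, this tends to zero. Otherwise, the upper and lower limits of the left-hand side are positive and finite, and their ratio is $1+O(\mu^{-1})$. Letting $\mu\to\infty$ proves \eqref{eq:Q} with $\mathfrak D(T):=\lim_{\mu\to\infty}W_\mu(T)/W_\mu(T_*)$. \qed

\section{Identification of the limit}

It is enough to prove that each sequence $\delta\to0$ has a subsequence along which the conclusions of Theorem~\ref{thm:main} hold. We may therefore assume the conclusions of Theorems~\ref{thm:spectra} and~\ref{thm:pfaffians}, and pass to further subsequences when needed.

\subsection{From Pfaffians to probabilities}\label{sec:signs}
Let $\ZZ_\delta(\alpha):=\sum_\DD e^{X_\DD(\alpha)}$, so that the left-hand side of \eqref{eq:main} equals $\ZZ_\delta(\alpha)/\ZZ_\delta(0)$.

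\begin{lmma}\label{lem:apriori}
We have $\ZZ_\delta=\sum_sc_{s,\delta}\ZZ_{s,\delta}$ with constants $|c_{s,\delta}|\le1$. Moreover, $\ZZ_\delta(\alpha)\le CN_\delta$ for each $\alpha\in\AA$, and $\ZZ_\delta(0)\ge cN_\delta$. In particular, dimer covers exist for small $\delta$.
\end{lmma}

\begin{proof}
Since $N_\delta>0$, there is a cover $\DD_0$. By \eqref{eq:signs}, $\varsigma_0(\DD)\varsigma_0(\DD_0)$ is a $\pm1$-valued function of $[\DD+\DD_0]$. Extend it by $1$ to the remaining classes, expand it in characters of $H_1(\Sigma;\Z_2)$, and use the first identity in \eqref{eq:signs}. This gives $1=\sum_sc_{s,\delta}\varsigma_s(\DD)$ for all $\DD$, which is the first claim. The upper bound follows from Theorem~\ref{thm:pfaffians}. Finally, \eqref{eq:N} and the Cauchy--Schwarz inequality give
\[
N_\delta^2\le\ZZ_\delta(\alpha_*)^2\le\ZZ_\delta(0)\ZZ_\delta(2\alpha_*)\le CN_\delta\ZZ_\delta(0).\qedhere
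\]
\end{proof}

For $\psi\in\HH$, define
\[
w_\delta(\psi):=N_\delta^{-1}\,\#\{\DD:\psi(\DD)=\psi\},\qquad w_{s,\delta}(\psi):=N_\delta^{-1}\!\!\sum_{\DD:\,\psi(\DD)=\psi}\!\!\varsigma_s(\DD).
\]
In the non-bipartite case, covers with the same instanton component may have different signs. The next lemma shows that the resulting cancellations lose no information.

\begin{lmma}\label{lem:max}
For each $\psi$ we have $w_\delta(\psi)=\max_s|w_{s,\delta}(\psi)|$.
\end{lmma}

\begin{proof}
Call $\DD$ and $\DD'$ equivalent if $[\DD+\DD']=0$. We claim that the covers with a given instanton component form at most two equivalence classes. By \eqref{eq:signs}, one can then choose $s$ so that all of them have the same sign, which proves the lemma.

Let $\psi(\DD)=\psi(\DD')$. The group $H_1(\tS;\Z)$ has no torsion, so the integer cycle $\omega_\DD-\omega_{\DD'}$ is the boundary of an integer-valued function $H$ on the faces of the lifted graph. If $\tS$ is disconnected, we restrict $H$ to one sheet and reduce it modulo $2$ to get $[\DD+\DD']=0$. If $\tS$ is connected, then $H+H\circ\sigma$ has zero boundary and is therefore a constant $n(\DD,\DD')$. Its parity does not depend on the choice of $H$, and $n(\DD,\DD')+n(\DD',\DD'')\equiv n(\DD,\DD'')\pmod 2$. If $n(\DD,\DD')$ is even, then $H$ modulo $2$ descends to $\Sigma$, and again $[\DD+\DD']=0$. This proves the claim.
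\end{proof}

\subsection{The Gaussian Free Field component}\label{sec:gff}
For $\alpha,\alpha'\in\AA$, the function $t\mapsto N_\delta^{-1}\ZZ_{s,\delta}(\alpha+t\alpha')$ extends to an entire function. Its modulus is at most $N_\delta^{-1}\ZZ_\delta(\alpha+(\Re t)\alpha')$, which is convex in $\Re t$. By Lemma~\ref{lem:apriori}, these entire functions are locally bounded uniformly in $\delta$. By Vitali's theorem, $Q_s(\alpha+t\alpha')$ is analytic in $t$, and \eqref{eq:Q} can be differentiated in $t$.

Suppose that $Q_s(\alpha)>0$. We define the \emph{mean height form} $\mathfrak m_{s,\alpha}$ by
\begin{equation}\label{eq:mean}
\langle*\alpha',\mathfrak m_{s,\alpha}\rangle:=\tfrac12\,\partial_t\log Q_s(\alpha+t\alpha')\big|_{t=0}=\lim_{\delta\to0}\sum_{xy}\alpha'(xy)\Big(K_{s,\alpha}(x,y)K_{s,\alpha}^{-1}(y,x)-\frac1p\Big),
\end{equation}
where the sum is over the edges of $\GG_\delta$. Being a pointwise limit of distributions, $\mathfrak m_{s,\alpha}$ is an odd $1$-form on $\tS'$ with distributional coefficients. We first bound it near the cone points.

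\begin{lmma}\label{lem:growth}
If $Q_s(\alpha)>0$, then $\mathfrak m_{s,\alpha}=O(\varrho^{-1-2\varepsilon})$ near each cone point.
\end{lmma}

\begin{proof}
The operator $T_{s,\alpha}$ is invertible, so $\|T_{\delta,\alpha}^{-1}\|\le C$. Let $r$ be so small that $\alpha=0$ on $\{\varrho<4r\}$, let $\delta\ll r$, and let $x\in A_r$. The disc $B(x,\frac14r)$ is flat and embedded because all cone angles are at least $\frac\pi3$. Take a cutoff $\chi$ supported in this disc, equal to $1$ on $B(x,\frac18r)$, with gradient $O(r^{-1})$. Put
\[
F:=K_{s,\alpha}^{-1}(\,\cdot\,,x)-\chi K_\C^{-1}(\,\cdot\,,x),\qquad g:=T_{\delta,\alpha}F=-[T_\delta,\chi]K_\C^{-1}(\,\cdot\,,x).
\]
The function $g$ is supported in $\{\frac12r<\varrho<3r\}$ and vanishes on $B(x,\frac1{10}r)$. By \eqref{eq:plane}, $\|g\|\le C\delta r^{-1}$.

If $\|F'\|=1$, then \eqref{eq:noconc} gives $\|T_{\delta,\alpha}^{-1}F'\|_{\{\varrho<3r\}}\le Cr^{1+\lambda}$. Since $\langle F,F'\rangle=-\langle g,T_{\delta,\alpha}^{-1}F'\rangle$, it follows that $\|F\|\le C\delta r^\lambda$. Now apply \eqref{eq:cone}, noting that $\|T_\delta F-g\|\le C\|F\|$. We get
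\[
\|F\|_{B(x,r/10)}\le Cr^{1+\lambda}\big(\delta r^{-1-\lambda}+\delta r^\lambda\big)\le C\delta r^{-2\varepsilon}.
\]
By Lemma~\ref{lem:local}(i), $|F(y)|\le C\delta r^{-1-2\varepsilon}$ for $y\sim x$. By \eqref{eq:plane}, the expression in parentheses in \eqref{eq:mean} equals $K(x,y)F(y)$. Hence $|\langle*\alpha',\mathfrak m_{s,\alpha}\rangle|\le Cr^{-1-2\varepsilon}\|\alpha'\|_{L^1}$ for all $\alpha'$ supported in $A_r$.
\end{proof}

\begin{lmma}\label{lem:mean}
If $Q_s(\alpha)>0$, then $\mathfrak m_0:=\mathfrak m_{s,\alpha}-\pi^{-1}\Pi{*\alpha}$ belongs to $\HH$.
\end{lmma}

\begin{proof}
Let $\varphi$ be a smooth odd function on $\tS$ that is locally constant near the preimage of $\VV$. Since $X_\DD(d\varphi)=0$ for all $\DD$, we have $\langle*d\varphi,\mathfrak m_{s,\alpha}\rangle=0$. Theorem~\ref{thm:spectra}(ii) with an exact form $b$ shows that $\mathfrak D(T_{s,\alpha-t*d\varphi})$ does not depend on $t$. Differentiating \eqref{eq:Q} then gives $\langle d\varphi,\mathfrak m_{s,\alpha}\rangle=\pi^{-1}\langle d\varphi,*\alpha\rangle$. Thus
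\[
\langle d\varphi,\mathfrak m_0\rangle=\langle*d\varphi,\mathfrak m_0\rangle=0.
\]
Since $\mathfrak m_0$ is odd, the corresponding integrals over $\tS$ also vanish when $\varphi$ is not odd. By Weyl's lemma, $\mathfrak m_0$ is harmonic on $\tS'$. Taking $\varphi=1$ near one puncture, we also see that $\mathfrak m_0$ and $*\mathfrak m_0$ have zero periods around it. Hence, near this puncture, $\mathfrak m_0=\Re\,dq$ for a single-valued holomorphic function $q$.

The form $\Pi{*\alpha}$ is smooth on $\tS$, so it is $O(\varrho^{-1})$ in the flat metric. By Lemma~\ref{lem:growth}, $q=O(\varrho^{-2\varepsilon})$. The cone angle of $\tS$ at the puncture is at most $2\Theta_v$, so a holomorphic coordinate $\zeta$ centered there satisfies $|\zeta|\le C\varrho^{\pi/\Theta_v}$. Since $2\varepsilon\Theta_v<\pi$, we get $q=o(|\zeta|^{-1})$. Hence the singularity is removable.
\end{proof}

Each element of $\HH$ is the harmonic part of a closed form in $\AA$: subtract the differential of a primitive cut off near the cone points, and take the odd part. For $\alpha\in\AA$, let $\alpha^{\mathrm c}\in\AA$ be a closed form with the same harmonic part as $\alpha$.

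\begin{prop}\label{prop:gff}
For all $s$ and $\alpha\in\AA$ we have
\[
N_\delta^{-1}\ZZ_{s,\delta}(\alpha)=e^{\|\Pi*\alpha\|^2/2\pi}\sum_\psi w_{s,\delta}(\psi)e^{\langle*\alpha,\psi\rangle}+o(1).
\]
The same holds with $\ZZ_\delta$ and $w_\delta$ in place of $\ZZ_{s,\delta}$ and $w_{s,\delta}$.
\end{prop}

\begin{proof}
Let $\alpha':=\alpha-\alpha^{\mathrm c}$ and $\alpha_t:=\alpha^{\mathrm c}+t\alpha'$. The form $*\alpha'$ is orthogonal to $\HH$, and $\Pi{*\alpha_t}=t\,\Pi{*\alpha}$. By Lemma~\ref{lem:mean},
\[
\partial_t\log Q_s(\alpha_t)=2\pi^{-1}t\,\|\Pi{*\alpha}\|^2\qquad\text{whenever }Q_s(\alpha_t)>0.
\]
The function $Q_s(\alpha_t)$ is analytic. Hence $Q_s(\alpha_t)=e^{t^2\|\Pi*\alpha\|^2/\pi}Q_s(\alpha^{\mathrm c})$ for all $t$, including the case when it vanishes identically. Each subsequential limit $Y(t)$ of $N_\delta^{-1}\ZZ_{s,\delta}(\alpha_t)$ is a continuous square root of this function, so $Y(1)=e^{\|\Pi*\alpha\|^2/2\pi}Y(0)$. By \eqref{eq:psi}, $X_\DD(\alpha^{\mathrm c})=\langle*\alpha,\psi(\DD)\rangle$, which gives the first claim. The second follows by summing over $s$ with the coefficients from Lemma~\ref{lem:apriori}.
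\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:final}
Applying Lemma~\ref{lem:apriori} to closed forms, we see that $\sum_\psi w_\delta(\psi)e^{\langle a,\psi\rangle}$ is bounded as $\delta\to0$ for each $a\in\HH$. Along a subsequence, $w_\delta\to w$ and $w_{s,\delta}\to w_s$ pointwise on $\psi_0+\Lambda$, and their Laplace transforms converge as well. By the same lemma, $w$ is not identically zero. Define real-analytic functions
\[
Y_s(a):=e^{-\|a\|^2/2\pi}\sum_\psi w_s(\psi)e^{\langle a,\psi\rangle},\qquad a\in\HH.
\]
Write the Hodge decomposition $*\alpha=\Pi{*\alpha}+\gamma+a$, where $\gamma$ is coexact and $a\in\HH$. Comparing Proposition~\ref{prop:gff} with \eqref{eq:Q}, we obtain
\[
\mathfrak D(T_{s,\alpha})=e^{-\|\gamma\|^2/\pi}\,Y_s(a)^2.
\]

Let $\ell\in\Lambda$. It is the harmonic part of $\beta=b-\sigma^*b$ for some form $b$ as in Theorem~\ref{thm:spectra}(ii). Replacing $\alpha$ with $\alpha-\pi*\beta$ adds the closed form $\pi\beta$ to $*\alpha$. This keeps $\gamma$ unchanged and replaces $a$ with $a+\pi\ell$. By Theorem~\ref{thm:spectra}(ii),
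\[
Y_{s+s_b}(a+\pi\ell)=\pm Y_s(a)\qquad\text{for all }a\in\HH,
\]
where the sign can be chosen independently of $a$ by analyticity. Comparing the coefficients of $e^{\langle a,\psi\rangle}$ on the two sides gives
\[
|w_{s+s_b}(\psi+\ell)|\,e^{\frac\pi2\|\psi+\ell\|^2}=|w_s(\psi)|\,e^{\frac\pi2\|\psi\|^2},\qquad\psi\in\psi_0+\Lambda.
\]
Now take the maximum over $s$ and use Lemma~\ref{lem:max}. It follows that $w(\psi)e^{\frac\pi2\|\psi\|^2}$ is invariant under $\Lambda$, and hence equals a positive constant on $\psi_0+\Lambda$. This proves item (i). Item (ii) follows from the second claim of Proposition~\ref{prop:gff} after dividing by $N_\delta^{-1}\ZZ_\delta(0)=\sum_\psi w_\delta(\psi)$. \qed

\end{document}
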